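\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem,fullpage}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{K3 Surfaces and Algebraic Independence of Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
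\begin{abstract}
We prove a measure of algebraic independence for the periods of an arbitrary K3 surface over a number field. If the transcendental lattice has rank $N$, the measure bounds from below the distance between the period matrix and any variety over $\Q$ of dimension less than $N/2$. In particular, at least $N/2$ of the periods are algebraically independent. The range $N/2$ is optimal for surfaces with complex multiplication. The auxiliary functions in the proof are vector-valued modular forms on orthogonal groups of very large rank.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
Let $\mathcal X$ be a projective K3 surface over $\Qb\subset\C$ of Picard rank $\rho$. Its transcendental lattice has rank $N=22-\rho$ and signature $(2,N-2)$. Choose a basis $\gamma_1,\dots,\gamma_N$ of this lattice, and a basis $\eta_1,\dots,\eta_N$ of the orthogonal complement of the divisor classes in $H^2_{\dR}(\mathcal X/\Qb)$. The normalized period matrix of $\mathcal X$ is
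\begin{equation}\label{eqn:periods}
\Pi=\Big(\frac1{2\pi i}\int_{\gamma_b}\eta_a\Big)_{a,b}.
\end{equation}

A K3 surface can be specified by an equation or by its periods, and orthogonal modular forms lead from the second description to the first. Clingher, Malmendier and Williams \cite{CMW} made this explicit for the surfaces of Picard rank at least $13$ with automorphism group $(\Z/2\Z)^2$. They identified the coefficients of a Weierstrass-type equation with generators of a ring of modular forms. Further families are treated in \cite{Sak,CMW2}. These coefficients play the role that $g_2$ and $g_3$ play for elliptic curves.

The present paper concerns the arithmetic of this correspondence: if the equation is algebraic, how far from algebraic are the periods? For elliptic curves, Chudnovsky \cite{Chu} proved that at least two of the periods and quasi-periods are algebraically independent, and Philibert \cite{Phb} gave a sharp quantitative form. For K3 surfaces, Grothendieck's period conjecture predicts that $\trdeg\Q(\Pi)$ is the dimension of the Hodge group. By a theorem of Zarhin \cite{Zar}, this dimension is at least $N/2$, with equality in the case of complex multiplication. We prove the bound $N/2$, in quantitative form, for every K3 surface over $\Qb$.

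\subsection{Statement of Results}
The natural setting is somewhat more general. An \emph{abelian motive} is an object of the Tannakian category of motives for absolute Hodge cycles generated by abelian varieties \cite[II.6]{DMOS}.

\begin{defn}
An \textbf{arithmetic K3 structure} of rank $N$ is an abelian motive over $\Qb$ whose Betti realization $T_\Q$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It is a Hodge structure of type $(1,-1),(0,0),(-1,1)$ with Hodge numbers $1,N-2,1$.
\item It is polarized by a symmetric form $\langle\,,\rangle$ of signature $(2,N-2)$, positive on the real plane underlying $T^{1,-1}\oplus T^{-1,1}$.
\item The line $T^{1,-1}$ lies in no proper subspace of $T_\C$ defined over $\Q$.
\end{enumerate}
We write $T_{\dR}\subset T_\C$ for the de Rham realization, which is a $\Qb$-form of $T_\C$.
\end{defn}

The transcendental part of $H^2(\mathcal X)(1)$ is an example \cite[II.6.26]{DMOS}. So are its analogues for cubic fourfolds and for hyperk\"ahler varieties with $b_2>3$ \cite{An96}.

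Fix $1\le j\le N$, linearly independent vectors $\gamma_1,\dots,\gamma_j\in T_\Q$, and a basis $\eta_1,\dots,\eta_N$ of $T_{\dR}$. Set
\[
\Pi=\big(\langle\eta_a,\gamma_b\rangle\big)\in\C^{N\times j},\qquad \kappa=\frac{Nj}{N+j}.
\]
For $j=N$ we have $\kappa=N/2$, and for a K3 surface we recover (\ref{eqn:periods}). We write $\hat h(W)$ for the canonical height of an affine variety $W$ over $\Q$, as in \cite{DKS}. If $W$ is the Galois orbit of a point of degree $D$, this is $D$ times the Weil height of the point.

\begin{thm}\label{main1}
Let $\Pi$ be attached as above to an arithmetic K3 structure. Let $0\le t<\kappa$ be an integer and let $\varepsilon>0$. Then there is a constant $c>0$ with the following property. For every variety $W\subset\mathbb A^{Nj}$ defined over $\Q$, of pure dimension $t$ and degree $D$, and every $h\ge\max\{\hat h(W),(2D)^c\}$, one has
\[
\log\dist\big(\Pi,W(\C)\big)\ \ge\ -\,h\,(D\log h)^{\frac{t+1}{\kappa-t}+\varepsilon}.
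\]
\end{thm}

Suppose that $\kappa$ is an integer and $t=\kappa-1$. Up to a power of $\log h$, the bound is then $-hD^{\kappa+\varepsilon}$. For $\varepsilon=0$ this is the order of magnitude given by the box principle for polynomials in $\kappa$ numbers. Applying Theorem~\ref{main1} to the Zariski closure of $\Pi$ over $\Q$ gives:

\begin{thm}\label{main2}
The periods of an arithmetic K3 structure of rank $N$ over any $j$ linearly independent rational classes have transcendence degree at least $Nj/(N+j)$. In particular, the matrix (\ref{eqn:periods}) of a K3 surface over $\Qb$ satisfies
\[
\trdeg\Q(\Pi)\ \ge\ 11-\rho/2 .
\]
\end{thm}

Thus every K3 surface over $\Qb$ of Picard rank one has at least eleven algebraically independent periods. The same holds for every smooth cubic fourfold over $\Qb$ without nonzero primitive Hodge classes.

The transcendence degree never exceeds the dimension of the Hodge group \cite[I.1.6, I.2.11]{DMOS}. It therefore equals $N/2$ in the case of complex multiplication with $j=N$, and the range $t<\kappa$ cannot be enlarged there. For a structure with Hodge group $\mathrm{SO}(N)$ the expected value is $N(N-1)/2$, which the method does not reach. Nor does the method show that $\pi$ is independent of the normalized periods.

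For the inverse period map, Theorem~\ref{main2} reads as follows.

\begin{cor}\label{cor:modular}
Let $S$ be a lattice of rank $20-n$, $n\ge1$, whose complement in the K3 lattice has an isotropic vector. Let $z=(z_1,\dots,z_n)$ be rational linear coordinates on the associated tube domain. Consider an algebraic family of $S$-polarized K3 surfaces over $\Qb$ whose period map is locally biholomorphic. Let $z_0$ be the period of a fiber of Picard rank $20-n$ over an algebraic point. Let $\varphi_1,\dots,\varphi_n$ be local coordinates at that point, defined over $\Qb$ and regarded as functions of $z$. Then
\[
\trdeg\Q\Big(z_0,\ \frac{\partial\varphi_a}{\partial z_b}(z_0),\ \frac{\partial^2\varphi_a}{\partial z_b\partial z_c}(z_0)\ \Big|\ 1\le a,b,c\le n\Big)\ \ge\ \frac n2+1 .
\]
\end{cor}

In the families of \cite{CMW} one can take for the $\varphi_a$ weight-zero ratios of the Weierstrass coefficients, wherever these are local coordinates. In Picard rank $13$ this gives five algebraically independent numbers.

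The proof of Theorem~\ref{main1} runs as follows, say for $j=N$. We embed $T_\Q\oplus\Q^N$ in many ways into a quadratic space of signature $(2,r-2)$, with $r$ very large. There are about $q^{2Nr}$ bounded embeddings with denominator $q$. They give Hecke translates of algebraic points, all with the same periods. Their restrictions to the graph of a fixed isomorphism $\Q^N\to T_\Q$ take only about $q^{Nr}$ values. Hence these points, \emph{together with all their Galois conjugates}, lie on few leaves of the Gauss--Manin foliation (Sections 2 and 3). The box principle then gives many vector-valued modular forms that are very small on all these leaves (Section 4). A zero estimate based on monodromy shows that the forms do not vanish to high order at all of the points (Section 5). Their traces are small polynomials in $\Pi$ without common zeros nearby, and the arithmetic Nullstellensatz finishes the proof (Section 6).

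\subsection{Previous work}
Chudnovsky's bound of two also holds for abelian varieties \cite{Chu}. Nesterenko's theorem \cite{Nes} gives a modular proof of it for elliptic curves. For K3 surfaces, the Kuga--Satake construction gives access to W\"ustholz's analytic subgroup theorem, which governs linear relations. In this way one shows that a K3 surface over $\Qb$ with algebraic period point has complex multiplication \cite{Tre}, and one controls de Rham--Betti classes of low degree \cite{BC,KSV}. The theory of $G$-functions excludes relations of bounded degree at suitable points of a family \cite{An89,BBU}. These methods do not give a transcendence degree that grows with $N$.

Very recent preprints \cite{Pre1,Pre2} quote a formalized proof of the period conjecture for CM periods, and \cite{Pre3} appears to rely on a period theorem for general motives. I have not had access to those proofs and do not use them. Wherever the period conjecture holds, it contains Theorem~\ref{main2} and Corollary~\ref{cor:modular}. It does not imply Theorem~\ref{main1}, because a transcendence degree does not limit how closely a point can be approached by varieties of smaller dimension.

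Several ingredients of the proof are classical. Auxiliary functions that are small without prescribed zeros are due to Waldschmidt \cite{Wal}. The chain of ideals in Section 5.2 follows Philippon \cite{Phi} and Faltings \cite{Fal}. The use of an effective Nullstellensatz for large transcendence degree goes back to Masser and W\"ustholz \cite{MW}. Lemma~\ref{lem:hecke} is Kneser's neighbor construction. Passing to a larger orthogonal Shimura variety is a familiar device in other contexts; see for instance \cite{MP}.

\section{Geometric Aspects: Lattice Embeddings}

\subsection{Preliminaries}
The form $\langle\,,\rangle$ is a Hodge class, so it is $\Qb$-valued on $T_{\dR}$. Fix a generator $\omega\in T_{\dR}$ of $T^{1,-1}$. Let $T\subset T_\Q$ be the lattice spanned by an orthogonal basis with integral norms. Put
\[
\Lambda=T\oplus\langle-1\rangle^{\oplus j},\qquad s=N+j,\qquad \nu=s/j,\qquad r_0=2+2s(s+1),
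\]
so that $\kappa=N/\nu$. Let $\alpha_1,\dots,\alpha_j$ be the standard basis of $\langle-1\rangle^{\oplus j}$. Let $\eta_1^*,\dots,\eta_N^*\in T_{\dR}$ be the basis dual to $(\eta_a)$, multiplied by a positive integer chosen so that
\begin{equation}\label{eqn:integral}
\textstyle\sum_a\Pi_{ab}\,\eta^*_a\in T\qquad(1\le b\le j).
\end{equation}
This is possible because the left side is the same multiple of $\gamma_b$.

Fix a real number $0<\delta<1/(2j)$, and then an integer $r$ with
\begin{equation}\label{eqn:r}
\delta^2jr/\nu>N^4+sr_0 .
\end{equation}
In particular $r>r_0$. Let $L=\langle1\rangle^{\oplus2}\oplus\langle-1\rangle^{\oplus r-2}$, $V=L\otimes\Q$ and $G=\mathrm{SO}(V)$. A superscript $+$ refers to the identity component of $G(\R)$. Let $\cA$ be one of the two components of
\[
\{Z\in V_\C:\ \langle Z,Z\rangle=0,\ \langle Z,\overline Z\rangle>0\}.
\]
It has dimension $d=r-1$. Let $\Gamma\subset G(\Q)^+\cap\mathrm O(L)$ be the image of a sufficiently small neat congruence subgroup of $\mathrm{Spin}(V)$.

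Let $\cI$ be the space of isometric embeddings $\iota\colon\Lambda_\R\to V_\R$ with $\iota\omega\in\cA$. By Witt's theorem, $G(\R)^+$ acts transitively on $\cI$. For an integer $m\ge0$ we write
\[
q=3^m,\qquad \cI_m=\{\iota\in\cI:\ q\,\iota(\Lambda)\subset L\}.
\]

Throughout, $C$ denotes a positive constant that may change from line to line. It depends only on $\Pi,\delta,r$ and the choices made in Sections 2 and 3. It never depends on $m$, on the parameters $k$ and $\xi$ introduced later, or on any subvariety under consideration. The phrase ``$m$ large'' is uniform in the same sense.

\begin{lem}\label{lem:hecke}
Let $\mathcal H=\{g\in G(\Q)^+:3gL\subset L\}$. The sets $\Gamma\backslash\mathcal H$ and $\Gamma\backslash\cI_0$ are finite, and $\cI_{m+1}=\mathcal H\,\cI_m$.
\end{lem}
\begin{proof}
For $g\in\mathcal H$, duality gives $3L\subset g^{-1}L\subset\frac13L$, so $\Gamma\backslash\mathcal H$ is finite. The finiteness of $\Gamma\backslash\cI_0$ is classical \cite[\S9]{Bor}. Clearly $\mathcal H\cI_m\subset\cI_{m+1}$.

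Conversely, let $\iota\in\cI_{m+1}$. The lattice $M=3^m\iota(\Lambda)$ is integral and $3M\subset L$. Put $L_1=M+(L+M)^\vee$. Then
\[
L_1^\vee=\{v\in L+M:\langle v,M\rangle\subset\Z\}=L_1 .
\]
The lattice $L_1$ agrees with $L$ at the prime $2$. So it is odd, unimodular and indefinite, and $L_1=gL$ for some $g\in\mathrm O(V)$. Composing with sign changes of $L$, we may take $g\in G(\Q)^+$. Now $3L_1\subset L$ gives $g\in\mathcal H$, and $M\subset L_1$ gives $g^{-1}\iota\in\cI_m$.
\end{proof}

\subsection{Counting embeddings}

\begin{lem}\label{lem:many}
There are subsets $\Sigma_m\subset\cI_m$, all contained in one compact subset of $\cI$, with $\#\Sigma_m\ge C^{-1}q^{s(r-r_0)}$.
\end{lem}
\begin{proof}
Write the form on $\Lambda$ as $\sum d_av_a^2$, with $d_1,d_2>0$. For $a=1,2$ let $\ell_a=n_av_a$, where $n_a\in\Z$ and $n_a^2>d_a$. The form $\beta=\ell_1^2+\ell_2^2-\sum d_av_a^2$ is diagonal with positive integer coefficients. Integral linear forms $\ell_3,\dots,\ell_r$ with $\sum_{i\ge3}\ell_i^2=q^2\beta$ give an isometric embedding
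\[
\iota=(\ell_1,\ell_2,\ell_3/q,\dots,\ell_r/q).
\]
The component containing $\iota\omega$ is determined by the sign of $\operatorname{Im}\big(\ell_1(\omega)\overline{\ell_2(\omega)}\big)$. For the right sign of $n_2$, all these embeddings therefore lie in $\cI_m$. They also lie in the compact set of embeddings with first coordinates $\ell_1,\ell_2$.

Choose $r-r_0$ of the forms $\ell_3,\dots,\ell_r$ freely, with coefficients at most $q/\sqrt{rs}$ in absolute value. The matrix of the sum of their squares has entries of absolute value at most $q^2/s$. Subtracting it from $q^2\beta$ leaves a diagonally dominant integer matrix. The corresponding form is a nonnegative integral combination of $s(s+1)/2$ squares of the shape $v_a^2$ or $(v_a\pm v_b)^2$. By Lagrange's theorem, it is a sum of $2s(s+1)=r_0-2$ squares of integral linear forms. Hence every free choice can be completed.
\end{proof}

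\begin{lem}\label{lem:few}
There are a compact set $\Omega\subset\cI$ and, for $m\ge1$, sets $\mathcal G_m\subset G(\R)^+$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\#\mathcal G_m\le Cm^2$ and $\cI_m\subset\Gamma\,\mathcal G_m\,\Omega$.
\item For $g\in\mathcal G_m$ and fixed $v\in\Lambda$, the vector $\iota(v)$ takes at most $C_vq^r$ values as $\iota$ runs through $\cI_m\cap g\Omega$.
\end{enumerate}
\end{lem}
\begin{proof}
A Siegel set is contained in the product of a split torus and a compact set. By reduction theory \cite[\S\S12--13]{Bor}, we thus have $\cI=\bigcup_A\Gamma A\Omega$ with $\Omega$ compact. Here $A$ runs through the real identity components of finitely many maximal $\Q$-split tori. Each $A$ is diagonal in a basis of $V$ contained in $L$, with characters $\chi_1^{\pm1},\chi_2^{\pm1},1,\dots,1$. The first four basis vectors are isotropic.

Let $\iota=a\iota'\in\cI_m$ with $a\in A$ and $\iota'\in\Omega$. Let $u$ be one of these four vectors, with character $\chi$. Since $\iota(\Lambda)^\perp$ is negative definite, some basis vector $v'$ of $\Lambda$ satisfies
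\[
q^{-1}\le|\langle u,\iota v'\rangle|=\chi(a)^{-1}|\langle u,\iota'v'\rangle|\le C\chi(a)^{-1}.
\]
Thus $\chi_i(a)^{\pm1}\le Cq$. After enlarging $\Omega$, we may round $a$ to a fixed lattice in $A\cong\R^2$. This leaves at most $Cm^2$ elements $g$ and proves (a).

In (b), the vector $q\iota(v)\in L$ lies in a box with sides $C_vq\chi(g)$, where $\chi$ runs through the $r$ characters. These sides are bounded below, and the product of the characters is $1$. So the box contains $O(q^r)$ lattice points.
\end{proof}

\section{Orthogonal modular forms}

\subsection{Modular forms as coordinates}
Let $X=\Gamma\backslash\mathbb P(\cA)$. Let $\cV$ be the flat bundle on $X$ with fiber $V_\C$, and let $\lambda\subset\cV$ be the tautological line bundle. The cone $\mathcal C=\Gamma\backslash\cA$ is the complement of the zero section of $\lambda$. Sections of $\lambda^w$ and $\lambda^w\otimes\cV$ are the scalar and $V_\C$-valued modular forms of weight $w$, that is, equivariant functions on $\cA$ that are homogeneous of degree $-w$. We use two groups of standard facts.

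First, the Kuga--Satake construction realizes $\cV$ inside $\operatorname{End}H^1_{\dR}$ of an abelian scheme \cite[\S3]{MP}. It provides models over $\Qb$ for $X$, $\cV$, $\lambda$, the pairing and the connection $\nabla$, compatibly with Hecke correspondences. The fiber at $x\in X(\C)$ is the realization of an abelian motive $\mathbf V_x$, whose formation commutes with $\operatorname{Aut}(\C/\Qb)$. For algebraic $x$, this motive is defined over $\Qb$ and has de Rham realization $\cV_x$. By Deligne's theorem \cite[II.6.25]{DMOS}, every Hodge morphism between abelian motives over $\Qb$ or $\C$ is a morphism of motives.

Second, let $\overline X$ be a smooth projective toroidal compactification over $\Qb$ with normal crossings boundary. The bundles have canonical extensions $\overline\lambda\subset\overline\cV$ over $\Qb$, and $\overline\lambda$ is the pullback of the ample Baily--Borel bundle \cite{Mum,Har}. Local monodromies are unipotent, so canonical extensions commute with pullback. Hodge norms of local sections of the extended bundles grow at most like powers of logarithms \cite{CKS}. In particular, a section that vanishes on the boundary has bounded Hodge norm.

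\begin{lem}\label{lem:coords}
There are a number field $K$ and, defined over $K$, finitely many scalar modular forms $x_a$, $V_\C$-valued modular forms $u_a$, and vector fields $\theta_a$ on $\mathcal C$ such that:
\begin{enumerate}[label=(\alph*)]
\item $x=(x_a)$ embeds $\mathcal C$ as a locally closed subvariety of an affine space. At every point, the $u_a$ span $V_\C$ and the $\theta_a$ span the tangent space.
\item $\theta_ax_b\in\cO_K[x]$ and $\nabla_{\theta_a}u_b\in\sum_c\cO_K[x]\,u_c$.
\item The $x_a$ and $u_a$ have positive weights and extend over $\overline X$.
\item For compact $B\subset\cA$, the quantities $x_a(gZ)$, $g^{-1}u_a(gZ)$ and $g^{-1}\theta_a(gZ)$ are bounded for $(g,Z)\in G(\R)^+\times B$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose cusp forms $f_i$ over $\Qb$, of large weight and without common zero on $X$. Since $f_i$ vanishes on the Baily--Borel boundary, the set $\mathcal C_i=\{f_i\ne0\}\subset\mathcal C$ is affine. Choose homogeneous generators of its coordinate ring and of the module of sections of $\cV$ over it. After multiplication by a high power of $f_i$, they extend over $\overline X$ and vanish on the boundary. Take these products and the $f_i$ as the $x_a$ and $u_a$. Then $\cO(\mathcal C_i)=\Qb[x][1/f_i]$.

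Next choose homogeneous generators of the module of vector fields on $\mathcal C_i$. Since $\cA\subset V_\C$, they are also sections of $\cV$. Multiply them by a high power of $f_i$ and by a suitable integer. They then extend, vanish on the boundary, and satisfy (b). This proves (a)--(c). Finally, (d) says that the Hodge norms are bounded.
\end{proof}

\subsection{Values on a Hecke orbit}
For $\iota\in\cI_m$, let $y(\iota)$ be the vector with coordinates
\[
x_a(\iota\omega),\qquad\langle u_a(\iota\omega),\iota\eta^*_b\rangle,\qquad\langle u_a(\iota\omega),\iota\alpha_b\rangle .
\]
It depends only on $\Gamma\iota$. Put $\mathcal Y_m=y(\cI_m)$. The \emph{house} of an algebraic number is the largest absolute value of its conjugates over $\Q$.

\begin{lem}\label{lem:arith}
After enlarging $K$, there is an integer $\Delta\ge2$ such that the following holds for all $m\ge1$. The set $\mathcal Y_m$ consists of at most $\Delta^m$ algebraic points and is stable under $\operatorname{Gal}(\Qb/K)$. Their coordinates have house at most $\Delta^m$ and become algebraic integers after multiplication by $\Delta^m$.
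\end{lem}
\begin{proof}
Let $\mathcal B=\lambda^{-1}\oplus\cV^{\oplus s}$. The vector dual to $\iota\omega$ and the vectors $\iota\eta_b^*$, $\iota\alpha_b$ define a point $\hat y(\iota)$ of $\mathcal B$, lying over a point $x\in X(\C)$.

The Hodge structure at $x$ is $T_\Q\oplus\Q^{r-N}$. Hence $\mathbf V_x$ is isomorphic to a motive defined over $\Qb$, and all conjugates of $x$ under $\operatorname{Aut}(\C/\Qb)$ carry isomorphic Hodge structures. There are only countably many such points, so $x$ is algebraic. Since $\iota$ is a morphism of motives, $\hat y(\iota)$ is algebraic as well.

The set $\mathcal H$ defines a finite \'etale correspondence $\pi_1,\pi_2\colon X'\to X$ with an isomorphism $\pi_1^*\mathcal B\to\pi_2^*\mathcal B$. Choose $K$ so that these data and each point of the finite set $\hat y(\cI_0)$ are defined over $K$. By Lemma~\ref{lem:hecke}, the correspondence maps $\hat y(\cI_m)$ onto $\hat y(\cI_{m+1})$. This gives the Galois stability and the bound on the cardinality.

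Choose a normal crossings compactification $\overline X'$ on which $\pi_1$ and $\pi_2$ extend to maps to $\overline X$. The isomorphism extends to the canonical extensions. Choose flat projective models over $\cO_K$ to which $\overline{\mathcal B}$, $\pi_1$ and $\pi_2$ extend. Choose also continuous Hermitian metrics on $\overline{\mathcal B}$ at the archimedean places. By properness, each algebraic fiber of $\overline{\mathcal B}$ acquires an integral structure. A fixed nonzero integer multiple of the isomorphism extends to the model, and the isomorphism is bounded at the archimedean places by compactness. Hence each application of the correspondence multiplies denominators by a fixed integer, and norms by at most a fixed constant. By Lemma~\ref{lem:coords}(c), the coordinates of $y(\iota)$ are the values at $\hat y(\iota)$ of fixed regular functions on $\overline{\mathcal B}$, homogeneous on the fibers. The bounds follow.
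\end{proof}

\section{Certain auxiliary modular forms}

Let $\cP=\Gamma\backslash(\cA\times V_\C^j)$. This is a vector bundle of rank $jr$ over $\mathcal C$. The functions $x_a(Z)$ and $U_{ab}(Z,\phi)=\langle u_a(Z),\phi_b\rangle$ embed $\cP$ into a product of two affine spaces, linearly on the fibers. We call the images of the sets $\cA\times\{\phi\}$ the \textbf{leaves}.

The $\theta_a$ act on functions on $\cP$ by differentiation along the leaves. Using Lemma~\ref{lem:coords}(b), we lift them to derivations of the polynomial ring $\cO_K[x,U]$ that preserve the degree in $U$. For a word $w$ of length $|w|$ in the indices $a$, let $\theta^w$ be the corresponding composite.

For $\iota\in\cI$ and $\xi\in\C^{N\times j}$, define
\[
\phi_\iota(\xi)=\Big(\iota\big(\textstyle\sum_a\xi_{ab}\eta_a^*+\alpha_b\big)\Big)_{1\le b\le j},\qquad P_\iota(\xi)=\big(\iota\omega,\phi_\iota(\xi)\big)\in\cP .
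\]
Fix $c_1>sr$ with $3^{c_1}\ge\Delta$. Our parameters are
\begin{equation}\label{eqn:param}
l=\lfloor q^{\nu-\delta}\rfloor,\qquad Q=q^{N-2j\delta},\qquad J=d+jr+2,\qquad\text{and any integer } k\ge q^{c_1}.
\end{equation}
Note that $l\le k$ and $\Delta^m\le k$.

Let $\mathcal R$ be the space of complex polynomials of degree at most $k$ in $x$ and at most $l$ in $U$. Call $F\in\mathcal R$ \textbf{admissible} if its coefficients are integers of absolute value at most $2^k$. Induction on $|w|$ shows that, for admissible $F$ and $|w|\le Jk$,
\begin{equation}\label{eqn:deriv}
\deg_x\theta^wF\le Ck,\quad\deg_U\theta^wF\le l,\quad\text{and its coefficients have house at most }k^{Ck}.
\end{equation}

\begin{prop}\label{prop:aux}
For $m$ large there is a set $\mathcal S$ of admissible polynomials such that:
\begin{enumerate}[label=(\alph*)]
\item the span of $\mathcal S$ has codimension at most $Cm^2k^dq^{(\nu-2\delta)jr}$ in $\mathcal R$;
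\item $|\theta^wF(P_\iota(\Pi))|\le k^{Ck}\exp(-Qk)$ for all $F\in\mathcal S$, $|w|\le Jk$ and $\iota\in\cI_m$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $M=Qk$, and fix open sets $B_1\Subset B_2\Subset\cA$ with $\Omega\omega\subset B_1$. Consider the pairs $(g,\phi)$ with $g\in\mathcal G_m$ and $\phi=\phi_\iota(\Pi)$ for some $\iota\in\cI_m\cap g\Omega$. By (\ref{eqn:integral}) and Lemma~\ref{lem:few}, there are at most $Cm^2q^{jr}$ such pairs. For each of them, $g^{-1}\phi$ lies in a fixed compact set. By Lemma~\ref{lem:coords}(d), if $F$ is admissible then the function
\[
F_{g,\phi}(Z)=F(gZ,\phi)
\]
is bounded on $B_2$ by $\exp(Ck)\le\exp(M)$.

Cover $\overline{B_1}$ by finitely many coordinate polydiscs whose doubles lie in $B_2$. A holomorphic function bounded by $\exp(M)$ on $B_2$ is determined on $B_1$, up to an error $\exp(-M)$, by $CM^d$ Taylor coefficients, each given to precision $\exp(-CM)$. Such functions therefore fall into at most $\exp(CM^{d+1})$ classes, any two members of a class differing by at most $\exp(-M)$ on $B_1$.

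Let $\mathcal S$ be the set of admissible $F$ with $|F_{g,\phi}|\le\exp(-M)$ on $B_1$ for all pairs $(g,\phi)$. Let $n_0$ be the codimension of its span, and choose $n_0$ monomials that are linearly independent modulo this span. Consider their combinations with integer coefficients in $[0,2^k)$. No two of these lie in the same class for every pair $(g,\phi)$, since their difference would belong to $\mathcal S$. Hence
\[
kn_0\le Cm^2q^{jr}(Qk)^{d+1}.
\]
This is (a), because $d+1=r$ and $q^jQ=q^{(\nu-2\delta)j}$.

For (b) we may assume $\iota\in g\Omega$ with $g\in\mathcal G_m$. The value in question is obtained by applying $|w|$ of the vector fields $g^{-1}\theta_a(gZ)$ to $F_{g,\phi}$, and evaluating at a point of $\Omega\omega$. These vector fields are bounded on $B_1$. Apply Cauchy's inequality $|w|$ times, shrinking the radius by $1/(Ck)$ at each step. This gives the bound $(Ck)^{|w|}\exp(-M)$.
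\end{proof}

\section{A zero estimate}

The aim of this section is the following statement.

\begin{prop}\label{prop:zero}
Let $m$ be large and let $\xi\in\C^{N\times j}$ have rank $j$. Then $\theta^wF(P_\iota(\xi))\ne0$ for some $F\in\mathcal S$, $|w|\le Jk$ and $\iota\in\Sigma_m$.
\end{prop}

Let $\cZ\subset\cP$ be an irreducible closed subvariety, and let $Y$ be the closure of its image in $\mathcal C$. Put $e=\dim Y$ and $f=\dim\cZ-e$. Define $\deg\cZ$ to be $\deg Y$ times the degree of a general fiber of $\cZ\to Y$. Thus
\[
\deg\cZ=\overline\cZ\cdot H_1^eH_2^f,
\]
where $H_1,H_2$ are the hyperplane classes on the projective closures of the $x$-space and the $U$-space.

At a general point of $\cZ$, the intersection of $T\cZ$ with the tangent space of the leaf has some codimension $p$ in the latter. Clearly $p\ge d-e$. We call $\cZ$ \textbf{horizontal} if $p=d-e$.

\subsection{Horizontal subvarieties}

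\begin{lem}\label{lem:count}
If $\cZ$ is horizontal and $\xi$ has rank $j$, then
\[
\#\{\iota\in\Sigma_m:P_\iota(\xi)\in\cZ\}\le C\deg\cZ\cdot q^{\nu f+N^4}.
\]
\end{lem}
\begin{proof}
\emph{Step 1: branches.} Let $Y^0\subset Y$ be a smooth dense Zariski open subset. Lifts along the leaves of local vector fields on $Y^0$ are tangent to $\cZ$ at its general points, so their flows preserve $\cZ|_{Y^0}$. Therefore the preimage of $\cZ$ in $\cA\times V_\C^j$ is a locally finite union
\[
\textstyle\bigcup_{Y'}Y'\times\Phi_{Y'} .
\]
Here $Y'$ runs through the irreducible analytic components of the preimage of $Y$. The set $\Phi_{Y'}\subset V_\C^j$ is Zariski closed, of pure dimension $f$ and degree $\deg\cZ/\deg Y$. It is invariant under the stabilizer of $Y'$ in $\Gamma$, which is the monodromy group of $\cV$ on $Y^0$.

The points $\iota\omega$ with $\iota\in\Sigma_m$ lie in a fixed compact set $B$. We claim that at most $C\deg Y$ components $Y'$ meet $B$. Cover $B$ by finitely many open sets on which $x$ is injective. There is a radius $\varrho>0$ with the following property: for each $Z\in B$, the Euclidean $\varrho$-ball about $x(Z)$ meets the closure of $\mathcal C$ only inside the image of one of these sets, which contains $Z$. A component through $Z$ then gives a closed analytic subset of this ball passing through its center. By Lelong's inequality, its $2e$-dimensional volume is at least $C^{-1}$. For a fixed set of the cover, distinct components overlap in volume zero. The volume of $Y$ in a fixed bounded region is at most $C\deg Y$. This proves the claim.

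It remains to show, for one component $Y'$ with $\Phi=\Phi_{Y'}$, that at most $C\deg\Phi\cdot q^{\nu f+N^4}$ embeddings $\iota\in\Sigma_m$ satisfy
\begin{equation}\label{eqn:onbranch}
\iota\omega\in Y',\qquad\phi_\iota(\xi)\in\Phi .
\end{equation}
We may assume that there is at least one.

\emph{Step 2: a linear constraint on $\iota|_T$.} Let $T'\subset V$ be the smallest rational subspace with $Y'\subset T'_\C$. A very general $Z\in Y'$ makes $T'$ an irreducible Hodge structure of K3 type. Its endomorphism algebra is a number field $E$, which acts on $Z$ through an embedding $\sigma\colon E\to\C$. There are only countably many equations $\beta Z=\mu Z$ with $\beta\in\operatorname{End}_\Q T'$ and $\mu\in\Qb$. Since $Z$ is very general, $E$ therefore acts through $\sigma$ on every point of $Y'$. Put $n'=\dim_ET'$.

Let $\iota$ satisfy (\ref{eqn:onbranch}). Recall that $\omega$ lies in no proper rational subspace. This gives $\iota(T_\Q)\subset T'$. For $\beta\in E$, the same property applied to $\{v:\beta\iota v\in\iota(T_\Q)\}$ shows that $\beta$ preserves $\iota(T_\Q)$. The induced endomorphism of $T_\Q$ multiplies $\omega$ by $\sigma(\beta)$, and this determines it. So $T_\Q$ acquires an $E$-structure that does not depend on $\iota$. Consequently $[E:\Q]\le N$, and
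\begin{equation}\label{eqn:linear}
\iota|_T\in\operatorname{Hom}_E(T_\Q,T'),\qquad\dim_\Q\operatorname{Hom}_E(T_\Q,T')=Nn' .
\end{equation}

\emph{Step 3: monodromy.} We show that
\begin{equation}\label{eqn:orbit}
jn'\le f+N^3 .
\end{equation}
This is trivial if $n'\le\max(4,N)$, so assume $n'>\max(4,N)$. Then $T'\ne\iota(T_\Q)$, so the period map is not constant on $Y^0$. By the theorem of the fixed part, the connected algebraic monodromy group $\mathbf M$ is nontrivial. By the theorem of Deligne and Andr\'e \cite[Theorem 1]{An92}, it is normal in the derived group of the generic Hodge group.

By Zarhin \cite{Zar}, $E$ is totally real or CM. Accordingly, the Hodge group is the Weil restriction of the special orthogonal or the unitary group of $T'$ over $E$. Its derived group is almost simple over $\Q$, because $n'\ge5$, and hence equals $\mathbf M$. Write $T'_\C=\bigoplus_\tau T'_\tau$, with $\tau$ running through the embeddings of $E$. In the totally real case, $\mathbf M_\C=\prod_\tau\mathrm{SO}(T'_\tau)$. In the CM case, $\mathbf M_\C$ is the product over the pairs $\{\tau,\bar\tau\}$ of $\mathrm{SL}(T'_\tau)$, acting dually on $T'_{\bar\tau}$.

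The orthogonal projections to $\iota(T_\C)$ of the $j$ vectors in $\phi_\iota(\xi)$ are linearly independent, since $\xi$ has rank $j$. Hence so are their projections to $T'_\C$. Let $j_\tau\le j$ be the dimension spanned by their projections to $T'_\tau$. Then $\sum_\tau j_\tau\ge j$. The orbit of $\phi_\iota(\xi)$ under an orthogonal factor has dimension
\[
\tbinom{n'}2-\tbinom{n'-j_\tau}2\ge j_\tau n'-j^2 .
\]
Its orbit under a special linear factor has dimension at least
\[
n'^2-1-(n'-j_\tau)(n'-j_{\bar\tau})\ge(j_\tau+j_{\bar\tau})n'-2j^2 .
\]
So its $\mathbf M_\C$-orbit has dimension at least $jn'-[E:\Q]j^2\ge jn'-N^3$. This orbit lies in $\Phi$, which proves (\ref{eqn:orbit}).

\emph{Step 4: counting.} An affine variety of pure dimension $a$ and degree $b$ contains at most $bn^a$ points of a grid with $n$ values in each coordinate. This follows by induction on $a$, cutting with coordinate hyperplanes. The matrix entries of the elements of $\Sigma_m$ range over a set of at most $Cq$ numbers. By (\ref{eqn:linear}), there are thus at most $Cq^{Nn'}$ possibilities for $\iota|_T$. For each of them, $(\iota\alpha_1,\dots,\iota\alpha_j)$ lies in a fixed translate of $\Phi$, which leaves at most $C\deg\Phi\cdot q^f$ possibilities. Finally, $Nn'+f\le\nu f+N^4$ by (\ref{eqn:orbit}).
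\end{proof}

\subsection{Multiplicities}
For $1\le i\le J$, let $I_i$ be the ideal sheaf on $\cP$ generated by the $\theta^wF$ with $F\in\mathcal S$ and $|w|\le ik$. Let $\cZ_i$ be its zero set. Call $\cZ$ \textbf{persistent} if it is an irreducible component of both $\cZ_i$ and $\cZ_{i+1}$ for some $i<J$.

\begin{lem}\label{lem:bezout}
Let $m$ be large. Every persistent subvariety is horizontal and satisfies $jr-f\ge\delta jr/\nu$. For each $f$, the sum of $\deg\cZ$ over the persistent subvarieties with fiber dimension $f$ is at most $Cl^{jr-f}$.
\end{lem}
\begin{proof}
Let $\cZ$ be persistent, and fix a general point of $Y$. Choose $d$ of the $x_a$ that are local coordinates on $\mathcal C$ at this point. Choose $f$ of the $U_{ab}$ that are algebraically independent on the fiber of $\cZ$ over it. Consider a nonzero element of $\mathcal R$ involving only these variables, and expand it in the local coordinates. Its coefficients of lowest order are polynomials in the chosen $U_{ab}$, and they do not all vanish on the fiber. So at some point of $\cZ$ it vanishes to order at most $k$ along the leaf. Since $\cZ\subset\cZ_1$, it is not in the span of $\mathcal S$. Proposition~\ref{prop:aux}(a) now gives
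\[
\tbinom{k+d}d\tbinom{l+f}f\le Cm^2k^dq^{(\nu-2\delta)jr},\qquad\text{hence}\qquad q^{(\nu-\delta)f}\le Cm^2q^{(\nu-2\delta)jr}.
\]
Since $(\nu-\delta)(1-\delta/\nu)>\nu-2\delta$, this forces $f\le(1-\delta/\nu)jr$ for $m$ large.

Let $(\cO,\mathfrak p)$ be the local ring of $\cP$ at the generic point of $\cZ$. Let $\mathfrak q_n$ be the ideal of all $\psi\in\cO$ with $\theta^w\psi\in\mathfrak p$ for $|w|<n$. The Leibniz rule gives $\mathfrak p\mathfrak q_n\subset\mathfrak q_{n+1}$ and $I_i\cO\subset\mathfrak q_{k+1}$. Choose $p$ elements of $\mathfrak p$ whose differentials along the leaves are independent at a general point of $\cZ$. Their monomials of degree $n$ have independent leading terms along the leaves. They are therefore linearly independent in $\mathfrak q_n/\mathfrak q_{n+1}$ over $\cO/\mathfrak p$. Thus
\[
\operatorname{length}(\cO/I_i\cO)\ge\tbinom{k+p}p\ge k^p/d! .
\]

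Now fix $i,e,f$. The corresponding persistent subvarieties have codimension $n_1=(d-e)+(jr-f)$. Each is a component of the zero set of $n_1$ general linear combinations of the generators of $I_i$. As $\cP$ is smooth, its intersection multiplicity is at least the length above. Intersect $\overline\cP$ with these hypersurfaces one at a time. At each step, discard the components that contain none of our subvarieties. Since $H_1$ and $H_2$ are nef, (\ref{eqn:deriv}) gives
\[
\sum_\cZ\frac{k^p}{d!}\deg\cZ\le\overline\cP\cdot(CkH_1+lH_2)^{n_1}H_1^eH_2^f\le Ck^{d-e}l^{jr-f}.
\]
The last step uses $\overline\cP\cdot H_1^{d+1}=0$ and $l\le k$.

A term with $p>d-e$ would give $k\le Cl^{jr}\le Cq^{sr}$, which contradicts (\ref{eqn:param}) for $m$ large. So $p=d-e$ in every term, and the bound on the degrees follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
Suppose that $P_\iota(\xi)\in\cZ_J$ for all $\iota\in\Sigma_m$. At such a point, the local dimensions of $\cZ_1\supset\dots\supset\cZ_J$ lie between $0$ and $J-2$, so two consecutive ones agree. Hence the point lies on a persistent subvariety. By Lemmas~\ref{lem:count} and~\ref{lem:bezout},
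\[
\#\Sigma_m\le C\max_{jr-f\ge\delta jr/\nu}l^{jr-f}q^{\nu f+N^4}\le Cq^{sr-\delta^2jr/\nu+N^4}.
\]
For $m$ large, this contradicts Lemma~\ref{lem:many} and (\ref{eqn:r}).
\end{proof}

\section{Proofs of the main results}

\subsection{Small polynomials in the periods}

\begin{prop}\label{prop:poly}
Let $m$ be large, with $k,l,Q$ as in (\ref{eqn:param}). There are at most $k^C$ polynomials $R_i\in\Z[\xi]$, of degree at most $Cl$ and with coefficients bounded by $k^{Ck}$, that have no common zero of rank $j$ and satisfy
\[
|R_i(\Pi)|\le k^{Ck}\exp(-Qk).
\]
\end{prop}
\begin{proof}
For $F\in\mathcal S$ and $|w|\le Jk$, we can write $\theta^wF(P_\iota(\xi))=G_{F,w}(y(\iota),\xi)$ with $G_{F,w}\in\cO_K[y,\xi]$. By (\ref{eqn:deriv}), this polynomial has degree at most $Ck$ in $y$ and at most $l$ in $\xi$, and its coefficients have house at most $k^{Ck}$. For a monomial $\mu(y)$ of degree at most $k$, put
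\[
\Psi_{F,w,\mu}(\xi)=\Delta^{c_2mk}\sum_{y\in\mathcal Y_m}\mu(y)\,G_{F,w}(y,\xi),
\]
where $c_2$ is a sufficiently large fixed integer. Recall that $\Delta^m\le k$. By Lemma~\ref{lem:arith}, the coefficients of $\Psi_{F,w,\mu}$ lie in $\cO_K$ and have house at most $k^{Ck}$. Proposition~\ref{prop:aux}(b) applies to \emph{every} term of the sum, so
\[
|\Psi_{F,w,\mu}(\Pi)|\le k^{Ck}\exp(-Qk).
\]
Since $\#\mathcal Y_m\le k$, the monomials $\mu$ span all functions on $\mathcal Y_m$. Therefore a common zero $\xi$ of the $\Psi_{F,w,\mu}$ is a zero of every $G_{F,w}(y,\cdot)$ with $y\in\mathcal Y_m$. By Proposition~\ref{prop:zero}, it has rank less than $j$. Applying automorphisms of $\C$, we see that the same holds for each conjugate of this family under an embedding $\sigma\colon K\to\C$.

Choose members $\Psi_1,\dots,\Psi_n$ of the family that form a basis of its span, so that $n\le(l+1)^{Nj}$. With a new variable $v$, define $R_i\in\Z[\xi]$ by
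\[
\prod_{\sigma\colon K\to\C}\ \sum_{i=1}^nv^i\,\Psi_i^\sigma(\xi)=\sum_iv^iR_i(\xi).
\]
The $R_i$ vanish simultaneously only where one of the conjugate families does. Each $R_i$ is a sum of at most $k^C$ products. Every product has one factor belonging to the identity embedding, which is small at $\Pi$, and its other factors are bounded there by $k^{Ck}$. The stated bounds follow.
\end{proof}

\subsection{The measure of algebraic independence}
We use the following form of the strong arithmetic Nullstellensatz of D'Andrea, Krick and Sombra \cite[Theorem 2 of the Introduction]{DKS}. The height of a polynomial is the logarithm of the largest absolute value of its coefficients.

\begin{thm}\label{thm:DKS}
Let $W\subset\mathbb A^n$ be defined over $\Q$, of pure dimension $t$ and degree $D$. Let $R_1,\dots,R_a$ be integer polynomials with degrees in $[1,\ell]$ and heights at most $H$. Let $R_0$ be an integer polynomial that vanishes at their common zeros in $W$. Then
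\[
bR_0^\mu=A_1R_1+\dots+A_aR_a\quad\text{on }W
\]
for a nonzero integer $b$, an integer $\mu\ge0$ and integer polynomials $A_i$. Here $\mu$ and the degrees and heights of the $A_i$ are at most
\[
C(n,R_0)\,\ell^t\big(\ell\,\hat h(W)+DH+\ell D\log(2a)\big).
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main1}]
Choose $\delta$ so small that $\kappa'=(N-2j\delta)/(\nu-\delta)$ satisfies
\[
\kappa'>t,\qquad\frac{t+1}{\kappa'-t}<\frac{t+1}{\kappa-t}+\varepsilon .
\]
Then choose $r$ as in (\ref{eqn:r}). Note that $l^{\kappa'}\le Q\le Cl^{\kappa'}$.

Let $m$ be large and $k\ge q^{c_1}$. Suppose that some $\xi\in W(\C)$ lies within $\exp(-Qk)$ of $\Pi$. Let $R_0$ be a $j\times j$ minor with $R_0(\Pi)\neq0$. Then $|R_0(\xi)|\ge C^{-1}$, and the polynomials of Proposition~\ref{prop:poly} satisfy $|R_i(\xi)|\le k^{Ck}\exp(-Qk)$. Apply Theorem~\ref{thm:DKS} to $R_0$ and the nonzero polynomials among the $R_0R_i$, and evaluate at $\xi$. Since $|b|\ge1$, we obtain
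\begin{equation}\label{eqn:final}
Qk\le C_1\,l^t\,(lh+Dk\log k),
\end{equation}
with $C_1$ independent of $m,k,h$ and $W$.

Put $\Theta=D\log h$. Let $m$ be the least integer with $Q>3C_1l^t\Theta$, and let $k=\lceil lh/\Theta\rceil$. We take the constant $c$ in the condition $h\ge(2D)^c$ to be large. Then $\Theta$ is large, hence so is $m$, and minimality gives
\[
Q\le Cl^t\Theta,\qquad l\le C\Theta^{1/(\kappa'-t)} .
\]
Moreover, $h$ exceeds any prescribed power of $\Theta$. So we have $q^{c_1}\le k\le h^2$. The right side of (\ref{eqn:final}) is now at most $3C_1l^t\Theta k$, which is less than $Qk$. Hence no such $\xi$ exists, and
\[
-\log\dist(\Pi,W(\C))\le Qk\le Cl^{t+1}h\le Ch\,\Theta^{\frac{t+1}{\kappa'-t}}\le h\,\Theta^{\frac{t+1}{\kappa-t}+\varepsilon}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The Zariski closure of $\Pi$ over $\Q$ has pure dimension $\trdeg\Q(\Pi)$, and its distance from $\Pi$ is zero. By Theorem~\ref{main1}, its dimension is at least $\kappa$.
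\end{proof}

\subsection{The inverse period map}

\begin{proof}[Proof of Corollary~\ref{cor:modular}]
Let $\mathbb F$ be the algebraic closure of the field in the statement. The transcendental space of the given fiber is $T_\Q=S^\perp\otimes\Q$, of rank $n+2$. Write $Z(z)=(1,-\langle z,z\rangle/2,z)$ for the tube domain parametrization. An algebraic relative two-form, nonzero on the given fiber and divided by $2\pi i$, has class $\omega=\mu(z)Z(z)$. Put $\omega_a=\partial\omega/\partial\varphi_a$. The Gauss--Manin connection is defined over $\Qb$, so the functions
\[
\langle\omega_a,\omega_b\rangle=\mu^2\Big\langle\frac{\partial z}{\partial\varphi_a},\frac{\partial z}{\partial\varphi_b}\Big\rangle
\]
are regular near the given point and defined over $\Qb$. They form a nonsingular matrix.

A nonzero entry of this identity and its first derivatives show that $\mu$ and its first derivatives at $z_0$ lie in $\mathbb F$. Thus the vectors $\omega,\omega_1,\dots,\omega_n$ at $z_0$ lie in both $T_{\dR}$ and $T_\Q\otimes\mathbb F$. So does the unique isotropic vector $\omega'$ with $\langle\omega',\omega_a\rangle=0$ for all $a$ and $\langle\omega',\omega\rangle=1$. These $n+2$ vectors form a basis of $T_{\dR}$. Hence all periods lie in $\mathbb F$, and Theorem~\ref{main2} applies.
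\end{proof}

\end{document}
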